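\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\ch}{\mathsf{CH}}
\newcommand{\fin}{\mathsf{FIN}}
\newcommand{\covm}{\mathrm{cov}(\mathcal M)}
\newcommand{\types}{\mathscr T}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\V}{\mathbf V}
\DeclareMathOperator{\fu}{FU}
\DeclareMathOperator{\mor}{Mor}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\suc}{succ}

\begin{document}

\title{Union ultrafilters in models with few P-points}
\author{Claude}
\date{Autonomous unpublished manuscript}

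\begin{abstract}
Union ultrafilters are known to exist in various models of $\covm<\mathfrak c$. We strengthen this in two ways. We obtain a model with a stable ordered union ultrafilter and exactly two P-points up to isomorphism, which is the least possible number. We also obtain a model with a union ultrafilter and no selective ultrafilters, hence no ordered union ultrafilters. Along the way we prove in $\zfc$ that every union ultrafilter is stable.
\end{abstract}

\maketitle

\section{Introduction}

Let $\fin$ be the set of nonempty finite subsets of $\omega$, and for $X\subseteq\fin$ let $\fu(X)$ be the set of unions of nonempty finite subfamilies of $X$. For each finite colouring of $\fin$, Hindman's theorem provides an infinite pairwise disjoint $X$ with $\fu(X)$ monochromatic. This article concerns the ultrafilters that contain such a set for every colouring, and how little else their existence entails.

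\begin{definition}
Write $x<y$ for $\max(x)<\min(y)$. An infinite subset of $\fin$ that is linearly ordered by $<$ is a \emph{block sequence}. Let $u$ be an ultrafilter on $\fin$.
\begin{enumerate}
\item $u$ is a \emph{union ultrafilter} if it is generated by sets $\fu(X)$ with $X$ infinite and pairwise disjoint. It is \emph{ordered} if these $X$ can be taken to be block sequences.
\item A union ultrafilter $u$ is \emph{stable} if, given $A_n\in u$ for $n<\omega$, there is a pairwise disjoint $X$ such that $\fu(X)\in u$ and each $A_n$ includes $\fu(X\setminus F)$ for some finite $F$.
\end{enumerate}
\end{definition}

Blass and Hindman~\cite{blasshindman} showed that a union ultrafilter $u$ gives rise to two non-isomorphic P-points, its images $\min(u)$ and $\max(u)$. These are selective when $u$ is ordered~\cite{blass}. In the other direction, $\covm=\mathfrak c$ is equivalent to the generic existence of selective ultrafilters (Canjar~\cite{canjar}) and to that of stable ordered union ultrafilters (Eisworth~\cite{eisworth}). Fern\'andez-Bret\'on~\cite{source} gave three constructions of models with stable ordered union ultrafilters and $\covm<\mathfrak c$. Further examples are the Sacks model~\cite{fbhrusak} and a model of $\mathfrak u<\mathfrak d$ from Mildenberger's work on near coherence~\cite{mildenberger}. As for models with few special ultrafilters, Shelah~\cite{shelah} showed how to prescribe the number of selective ultrafilters and of P-points, and Raghavan and Stepr\=ans~\cite{rs} showed that there may be $\mathfrak c$ non-isomorphic selective ultrafilters and yet no stable ordered union ultrafilter.

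We prove that union ultrafilters can survive a far more drastic shortage of special ultrafilters than the failure of generic existence. Our results are the following.
\begin{enumerate}
\item[(A)] \emph{It is consistent that there is a stable ordered union ultrafilter $u$ and every P-point is isomorphic to $\min(u)$ or to $\max(u)$} (Theorem~\ref{twoppoints}).
\item[(B)] \emph{It is consistent that there is a union ultrafilter but there are no selective ultrafilters} (Theorem~\ref{noselective}).
\item[(C)] \emph{Every union ultrafilter is stable} (Theorem~\ref{stable}).
\end{enumerate}
The models for (A) and (B) satisfy $\covm=\mathfrak d=\omega_1<\omega_2=\mathfrak c$. By (A), the number of P-points in the theorem of Blass and Hindman cannot be improved, even for stable ordered union ultrafilters. By (B), the existence of a union ultrafilter does not imply the existence of an ordered one. Statement (C) settles a long-standing problem, which was open for ordered union ultrafilters as well (see~\cite{krautzberger} and~\cite[Section~2]{smythe}).

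In Section 2 we prove (C). In Section 3 we build the union ultrafilters that will be preserved. In Section 4 we describe a forcing notion that destroys a P-point, and in Section 5 we show that it preserves those union ultrafilters. Finally, in Section 6 we iterate it with countable support.

P-points and selective ultrafilters are always nonprincipal. Ultrafilters $U,U'$ on $\omega$ are \emph{nearly coherent} if $f(U)=f(U')$ for some finite-to-one $f$. The phrase ``for $u$-most $x$'' means for all $x$ in some member of $u$. We will use the following result.

\begin{theorem}[Blass~\cite{blass}, Theorem 4.2]\label{blassthm}
Let $u$ be a stable ordered union ultrafilter.
\begin{enumerate}
\item Every $2$-colouring of the pairs $x<y$ is constant on the pairs from some member of $u$.
\item For every function $g$ on $\fin$ there is a member of $u$ on which $g(x)$ is constant, or is a one-to-one function of $\min(x)$, of $\max(x)$, of $(\min(x),\max(x))$, or of $x$.
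\end{enumerate}
\end{theorem}

\section{Every union ultrafilter is stable}

Like several arguments in~\cite{blasshindman}, the proof below colours a finite set by the parity of a count; the novelty lies in what is counted. We were led to it by Zelenyuk's theorem on increasing chains of principal left ideals~\cite{zelenyuk}, although that theorem is not used.

\begin{theorem}\label{stable}
Every union ultrafilter is stable.
\end{theorem}

\begin{proof}
Let $u$ be a union ultrafilter and let $A_n\in u$ for $n<\omega$. Let $X_0$ be the family of singletons, and choose pairwise disjoint families $X_{n+1}$ with
\[
u\ni\fu(X_{n+1})\subseteq\fu(X_n)\cap A_n\cap\{x\mid\min(x)>n\}.
\]
Let $\nu(x)$ be the largest $n$ with $x\in\fu(X_n)$, so that $\nu(x)\leq\min(x)$. It suffices to find a pairwise disjoint $Z$, with $\fu(Z)\in u$, on which $\nu$ is finite-to-one.

Write $x\setminus i=\{j\in x\mid j\geq i\}$. Call a pair $x<y$ \emph{clean} if
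\[
\nu((x\setminus i)\cup y)=\min\{\nu(x\setminus i),\nu(y)\}\quad\text{for all }i\in x.
\]
The equality is automatic when $\nu(x\setminus i)\neq\nu(y)$, because if two of the three sets involved belong to $\fu(X_n)$, then so does the third. Thus the pair is clean if $\nu(y)>\max(x)$. It is also clean if no member of $X_{\nu(y)+1}$ meets both $x$ and $y$. So, given $x$ and $m$, every $y$ with $\nu(y)=m$ and sufficiently large minimum forms a clean pair with $x$.

For $\min(x)<k\leq\omega$ put $g_x(k)=\max\{\nu(x\setminus i)\mid i\in x\wedge i<k\}$, and note that $\nu(x)\leq g_x(k)<k$. Starting from $\omega$, apply $g_x$ repeatedly until a value $\leq\min(x)$ is reached. Let $N(x)$ be the number of steps and $h(x)$ the final value, so $\nu(x)\leq h(x)\leq\min(x)$. For a clean pair $x<y$,
\[
g_{x\cup y}(k)=\begin{cases}g_y(k)&\text{if }k>\min(y),\\ \min\{g_x(k),\nu(y)\}&\text{if }\min(x)<k\leq\min(y).\end{cases}
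\]
Hence the computation for $x\cup y$ reaches $h(y)$ after $N(y)$ steps, and we see that:
\begin{enumerate}
\item[(a)] if $\nu(y)>\max(x)$, then $N(x\cup y)=N(y)+N(x)$;
\item[(b)] if $\nu(y)\leq\min(x)<h(y)$, then $N(x\cup y)=N(y)+1$;
\item[(c)] if $h(y)\leq\min(x)$, then $h(x\cup y)=h(y)$.
\end{enumerate}
Choose a pairwise disjoint $Y$ with $\fu(Y)\in u$ such that $N$ has constant parity on $\fu(Y)$. Since $\nu$ is unbounded on $\fu(Y)$, (a) shows that the parity is even. So (b) never occurs in $\fu(Y)$, and every clean pair $x<y$ from $\fu(Y)$ satisfies
\begin{equation}\label{key}
\nu(y)\leq\min(x)\ \Longrightarrow\ h(x\cup y)=h(y)\leq\min(x).
\end{equation}

Call $m$ \emph{bad} if there are $y\in\fu(Y)$ with $\nu(y)=m$ and arbitrarily large minimum. Suppose that infinitely many integers are bad. Choose, in this order, a bad $n$; a $w\in Y$ with $\min(w)\geq n$; a bad $m>\min(w)$; an $x\in\fu(Y)$ with $\nu(x)=n$ and $\min(x)\geq m$, lying above $w$ and above every member of $X_{n+1}$ that meets $w$; and a $y\in\fu(Y)$ with $\nu(y)=m$ such that $x<y$ is clean. Let $z=x\cup y$. Then $\nu(z)=n$, and~\eqref{key} gives $h(z)=h(y)\geq m>\min(w)$. But $w<z$ is also clean, so~\eqref{key} gives $h(z)\leq\min(w)$, a contradiction.

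Thus some $n$ exceeds all bad integers, and any pairwise disjoint $Z$ with $u\ni\fu(Z)\subseteq\fu(Y)\cap\fu(X_n)$ is as required.
\end{proof}

In particular, the models of Raghavan and Stepr\=ans~\cite{rs} contain no ordered union ultrafilters at all.

\section{Towers of words}

Blass and Hindman~\cite[Theorem 4]{blasshindman} constructed, under $\ch$, a union ultrafilter that is not ordered. For (B) we need one that fails to be ordered on each of $\omega_1$ successively coarser scales. To preserve it, we will also need ultrafilters on finite tuples of disjoint sets, which we code as words.

A \emph{type} is a function $\tau:\omega_1\longrightarrow\omega$ with finite support. Types are ordered pointwise, and the \emph{alphabet} of $\tau$ is the finite set $L_\tau=\{\xi\mid\xi\leq\tau\}$. We write $\tau\res\beta$ for the type that agrees with $\tau$ below $\beta$ and vanishes elsewhere. We work in two settings at once. In the \emph{full setting}, which leads to (B), $\types$ is the set of all types. In the \emph{ordered setting}, which leads to (A), $\types=\{0\}$. In both, $\types_\beta$ is the countable set $\{\tau\in\types\mid\tau=\tau\res\beta\}$.

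For positive integers $M,m$, a partial map $g$ from $M$ onto $m$ is \emph{rigid} if $\min g^{-1}(i)$ increases with $i$. We define \emph{morphisms} between products of equally many positive integers by recursion. The only morphism between empty products is the identity. A morphism from $M\times L$ to $m\times L'$ is a partial map $(i,\xi)\longmapsto(g(i),\pi_i(\xi))$, where $g$ is rigid from $M$ onto $m$ and $\pi_i$ is a morphism from $L$ to $L'$ for each $i\in\dom(g)$. We regard $L_\tau$ as the product of the integers $\tau(\alpha)+1$, in \emph{decreasing} order of $\alpha$. Factors equal to $1$ on both sides make no difference, so this defines the set $\mor(\tau,\sigma)$ of morphisms from $L_\tau$ to $L_\sigma$. The following facts are immediate by induction.
\begin{enumerate}
\item[(M1)] Morphisms are onto and closed under composition, and $\mor(\tau,\sigma)\neq\varnothing$ if $\sigma\leq\tau$.
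\item[(M2)] Every nonempty subset of $L_\tau$ is the domain of a member of $\mor(\tau,0)$.
\item[(M3)] Given $\beta$, write each letter as $(\eta,\xi)$, where the \emph{upper part} $\eta$ consists of its coordinates $\geq\beta$. For $\pi\in\mor(\tau,\sigma)$ and fixed $\eta$, the map $\xi\longmapsto\pi(\eta,\xi)$ is either empty or of the form $\xi\longmapsto(\eta',\pi'(\xi))$ with $\pi'\in\mor(\tau\res\beta,\sigma\res\beta)$.
\end{enumerate}

\begin{lemma}\label{ramsey}
Given $\sigma\leq\tau$ in $\types$ and $c<\omega$, there is a $\theta\in\types$ such that, for every $c$-colouring of $\mor(\theta,\sigma)$, there is a $\pi\in\mor(\theta,\tau)$ with $\mor(\tau,\sigma)\circ\pi$ monochromatic.
\end{lemma}

\begin{proof}
We use induction on the number of factors. For one factor, the statement is the Graham--Rothschild theorem~\cite{gr} for a one-letter alphabet. Let $L_\tau=m\times L_{\tau'}$ and $L_\sigma=n\times L_{\sigma'}$, and let $M$ be given by that theorem for $n,m,c$. Applying the inductive hypothesis $M$ times, as in the usual product Ramsey theorem, we get a $\theta'$ that works for colourings of $\mor(\theta',\sigma')^M$ with any prescribed number of colours. Let $L_\theta=M\times L_{\theta'}$. Given a colouring $\chi$ of $\mor(\theta,\sigma)$, colour $\langle\rho_i\mid i<M\rangle$ by the function $g\longmapsto\chi(g,\langle\rho_i\mid i\in\dom(g)\rangle)$. We obtain $\pi_i\in\mor(\theta',\tau')$ such that, as long as $\rho_i\in\mor(\tau',\sigma')\circ\pi_i$ for each $i$, the value of $\chi$ depends only on $g$. Let $g^*$, rigid from $M$ onto $m$, be homogeneous for the resulting colouring. Then $\pi=(g^*,\langle\pi_i\mid i\in\dom(g^*)\rangle)$ works.
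\end{proof}

A \emph{word of type $\tau$} is a function from a finite subset of $\omega$ onto $L_\tau$. We let $W_\tau$ be the set of these words, and identify $W_0$ with $\fin$. For words, $\min$, $\max$ and $<$ refer to domains. Let $-x+A=\{y\mid x<y\wedge x\cup y\in A\}$. The ultrafilters on $W_\tau$ containing all sets $\{x\mid\min(x)>n\}$ form a compact right-topological semigroup $\gamma W_\tau$, where $A\in p+q$ if and only if $\{x\mid -x+A\in q\}\in p$; see~\cite{hs} for the theory of such semigroups. If $e$ is idempotent and $A\in e$, then $A^\star=\{x\in A\mid -x+A\in e\}$ belongs to $e$, and so does $-x+A^\star$ for every $x\in A^\star$~\cite[Lemma 4.14]{hs}.

A morphism $\pi\in\mor(\tau,\sigma)$ acts on words by $\pi x=\pi\circ x$, and induces a continuous homomorphism from $\gamma W_\tau$ to $\gamma W_\sigma$. A \emph{coherent system} is a family of idempotents $e_\tau\in\gamma W_\tau$, for $\tau\in\types$, such that $\pi(e_\tau)=e_\sigma$ whenever $\pi\in\mor(\tau,\sigma)$. For a finite $s\subseteq W_\sigma$ and a $y\in W_\tau$ lying above all members of $s$, let $s\oplus y$ consist of the members of $s$ together with all $\pi y$ and $z\cup\pi y$, for $z\in s$ and $\pi\in\mor(\tau,\sigma)$. For a coherent system and $A\in e_\sigma$, the Galvin--Glazer argument takes the form
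\begin{equation}\label{gg}
s\subseteq A^\star\ \Longrightarrow\ \{y\in W_\tau\mid s\oplus y\subseteq A^\star\}\in e_\tau\text{ for all }\tau\in\types.
\end{equation}

\begin{lemma}\label{coherent}
Let $K_\tau\subseteq\gamma W_\tau$, for $\tau\in\types$, be nonempty closed subsemigroups such that $\pi[K_\tau]\subseteq K_\sigma$ whenever $\pi\in\mor(\tau,\sigma)$. Then there is a coherent system with $e_\tau\in K_\tau$ for all $\tau$.
\end{lemma}

\begin{proof}
The elements $\langle p_\tau\rangle$ of $\prod_\tau K_\tau$ satisfying all the clopen requirements ``$A\in\pi(p_\tau)\Leftrightarrow A\in p_\sigma$'' form a compact semigroup. By the Ellis--Numakura lemma and compactness, it suffices to satisfy finitely many requirements. Let $\tau^*$ bound the types that they mention. Choose $\theta$ by applying Lemma~\ref{ramsey} once for each of these types, and let $q\in K_\theta$. Colour each $\rho\in\mor(\theta,\sigma)$ according to which of the finitely many relevant sets belong to $\rho(q)$. There is a $\rho^*\in\mor(\theta,\tau^*)$ that is homogeneous for all the types $\sigma$ mentioned. For $\tau\leq\tau^*$ pick any $\iota_\tau\in\mor(\tau^*,\tau)$; then $p_\tau=\iota_\tau\rho^*(q)$ satisfies the requirements.
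\end{proof}

A \emph{$\beta$-sequence} is a sequence $X$ of words $x_0<x_1<\cdots$ whose types $\tau_k$ belong to $\types_\beta$. It is \emph{cofinal} if the $\tau_k$ are nondecreasing and cofinal in $\types_\beta$. We write $X/k$ for the tail starting at $x_k$. For any $\tau\in\types$, a \emph{$\tau$-piece} of $x_k$ is a function $i\longmapsto(\eta,\pi x_k(i))$, denoted $(\eta,\pi x_k)$, where $\pi\in\mor(\tau_k,\tau\res\beta)$ and $\eta$ is the upper part of a letter of $L_\tau$. Let
\[
[X]_\tau=\{y\in W_\tau\mid y\text{ is a union of $\tau$-pieces of distinct terms of }X\}.
\]
We say that $y$ \emph{uses} those terms. If $\sigma\in\types_\beta$, then the $\sigma$-pieces are just the words $\pi x_k$, so $[X]_\sigma=\bigcup_k s_k$, where $s_0=\varnothing$ and $s_{k+1}=s_k\oplus x_k$. By (M2), $[X]_0$ is the $\fu$-set generated by the pairwise disjoint sets $x_k^{-1}(\xi)$. By (M3), each $\pi\in\mor(\tau,\sigma)$ maps $[X]_\tau$ into $[X]_\sigma$.

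Let $K_\tau(X)$ be the set of ultrafilters containing every $[X/k]_\tau$. If $y\in[X/k]_\tau$, then $-y+[X/k]_\tau\supseteq[X/m]_\tau$ for large $m$. Hence, for cofinal $X$, the sets $K_\tau(X)$ satisfy the hypotheses of Lemma~\ref{coherent}.

If $Y$ is a $\delta$-sequence with $\delta\geq\beta$, we write $Y\leq^*X$ when, after discarding finitely many terms of $Y$, each term of type $\tau$ belongs to $[X]_\tau$ and no term of $X$ is used by two of them. By (M3), for each $k$ there is then a $j$ with $[Y/j]_\tau\subseteq[X/k]_\tau$ for all $\tau$. In the ordered setting, $\leq^*$ is almost condensation of block sequences.

\begin{definition}
A \emph{tower} consists of cofinal $\delta$-sequences $X^\delta$ for $\delta<\omega_1$, with terms $x^\delta_k$ of types $\tau^\delta_k$, such that:
\begin{enumerate}
\item[(T1)] $X^\delta\leq^*X^\beta$ whenever $\beta<\delta$;
\item[(T2)] for all $\beta<\omega_1$ and $H:\types_\beta\times\omega\longrightarrow\omega$ there is a $\delta>\beta$ such that $\min(x^\delta_{k+1})>H(\tau^\delta_{k+1}\res\beta,\max(x^\delta_k))$ for all $k$;
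\item[(T3)] for each $\tau\in\types$, the filter $u_\tau$ generated by the sets $[X^\delta/k]_\tau$ is an ultrafilter.
\end{enumerate}
\end{definition}

Given a tower, the $u_\tau$ form a coherent system and $u=u_0$ is a union ultrafilter. By (M2), $\min(u_\tau)=\min(u)$ and $\max(u_\tau)=\max(u)$ for every $\tau$.

\begin{lemma}\label{exist}
Assume $\ch$. There is a tower in the full setting. In the ordered setting, every ordered union ultrafilter is generated by a tower.
\end{lemma}

\begin{proof}
List the pairs $(\beta_\delta,H_\delta)$ as in (T2), and the pairs $(\sigma_\delta,A_\delta)$ with $A_\delta\subseteq W_{\sigma_\delta}$, so that each occurs cofinally often and $\sigma_\delta\in\types_\delta$. At stage $\delta$, take a coherent system with $e_\tau\in\bigcap_{\beta<\delta}K_\tau(X^\beta)$. Let $A\in e_{\sigma_\delta}$ be $A_\delta$ or its complement. Fix a nondecreasing cofinal sequence $\langle\tau_k\rangle$ in $\types_\delta$ and an enumeration of $\delta$. Starting with $s_0=\varnothing$, use~\eqref{gg} to choose $x_k\in W_{\tau_k}$ above $x_{k-1}$ such that:
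\begin{itemize}
\item $s_{k+1}=s_k\oplus x_k\subseteq A^\star$;
\item $\min(x_k)>H_\delta(\tau_k\res\beta_\delta,\max(x_{k-1}))$ if $k>0$;
\item for each of the first $k$ ordinals $\beta<\delta$ in the enumeration, $x_k$ belongs to $[X^\beta]_{\tau_k}$ and uses only terms lying above $x_{k-1}$.
\end{itemize}
These requirements hold for $e_{\tau_k}$-most words. Letting $X^\delta=\langle x_k\mid k<\omega\rangle$ produces a tower.

Now let $u$ be an ordered union ultrafilter. By Theorem~\ref{stable} we can choose a block sequence $X^\delta$ satisfying (T1), with $\fu(X^\delta)\in u$ homogeneous for $A_\delta$. Theorem~\ref{blassthm}(1), applied to the relation $\min(y)>H_\delta(0,\max(x))$, lets us satisfy (T2) as well.
\end{proof}

From now on we fix a tower.

\begin{lemma}\label{diagonal}
Let $A_n\in u_\tau$ for $n<\omega$. For every sufficiently large $\delta<\omega_1$, we have $[X^\delta/(k+1)]_\tau\subseteq A_{\max(x^\delta_k)}$ for all but finitely many $k$.
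\end{lemma}

\begin{proof}
By (T1) there are $\beta$ and an increasing $H$ such that every $y\in[X^\beta]_\tau$ with $\min(y)>H(n)$ belongs to $A_n$. By (T2), some $\delta>\beta$ satisfies $\min(x^\delta_{k+1})>H(\max(x^\delta_k))$ for all $k$. By (T1), every larger $\delta$ satisfies this for all but finitely many $k$, which suffices.
\end{proof}

The next lemma is the reason for considering the full setting.

\begin{lemma}\label{noimages}
In the full setting, no selective ultrafilter is nearly coherent with $\min(u)$ or with $\max(u)$.
\end{lemma}

\begin{proof}
Otherwise $f(\varphi(u))$ is selective for some finite-to-one $f$ and some $\varphi\in\{\min,\max\}$. Apply Lemma~\ref{diagonal} to the sets $\{z\in\fin\mid f[z]\cap f[\{0,\ldots,n\}]=\varnothing\}$. We get $\beta$ and $m$ such that, for each $\delta\in\{\beta,\beta+1\}$, the sets $f[\dom(x^\delta_k)]$ with $k\geq m$ are pairwise disjoint. Let $M\in f(\varphi(u))$ meet each $f[\dom(x^{\beta+1}_k)]$, $k\geq m$, at most once.

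Let $\tau$ be the characteristic function of $\{\beta\}$, so that $L_\tau$ has two letters. By coherence there is a $y\in[X^\beta/m]_\tau\cap[X^{\beta+1}/m]_\tau$ whose two fibres $z_0,z_1$ satisfy $f(\varphi(z_i))\in M$. Each $\tau$-piece of a term of $X^\beta$ is constant, so $f(\varphi(z_0))\neq f(\varphi(z_1))$. Each $\tau$-piece of a term of $X^{\beta+1}$ takes both values, so $\varphi(z_0)$ and $\varphi(z_1)$ lie in the same $\dom(x_k^{\beta+1})$. This contradicts the choice of $M$.
\end{proof}

The last lemma of this section will drive our fusion arguments.

\begin{lemma}\label{selection}
Let $\sigma\in\types$, let $U$ be a P-point, and let $f:\omega\longrightarrow\omega$ be finite-to-one. For $\tau\in\types$ and $n<\omega$, let $C_{\tau,n}\in u_\tau$, $S_{\tau,n}\in U$ and $b(\tau,n)>n$ be given. Then there are a $\delta$ with $\sigma\in\types_\delta$, a $\delta$-sequence $Y$ with terms $y_k$ of types $\tau_k$, a set $S\in U$, and integers $n_0<n_1<\cdots$ with $n_0$ as large as desired, such that $[Y]_\sigma\in u_\sigma$ and, for all $k$,
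\begin{enumerate}
\item $y_k\in C_{\tau_k,n_k}$, $n_k\leq\min(y_k)$ and $b(\tau_k,\max(y_k))\leq n_{k+1}$;
\item $S\cap f^{-1}[n_k,n_{k+1})\subseteq S_{\tau_k,n_k}$.
\end{enumerate}
The lemma also holds with $U$, $f$, the sets $S_{\tau,n}$, $S$, and clause (2) omitted.
\end{lemma}

\begin{proof}
Choose $S_\tau\in U$ almost contained in every $S_{\tau,n}$. For each $\theta\in\types$ choose an increasing $H_\theta$ such that, for $\tau\leq\theta$ and $m\leq n$, we have $b(\tau,m)\leq H_\theta(n)$ and $S_\tau\setminus S_{\tau,n}\subseteq f^{-1}[0,H_\theta(n))$. With exponents denoting iteration, for $\tau\leq\theta$ let
\[
A^{\tau,\theta}_n=\{y\in W_\tau\mid\min(y)\geq H^3_\theta(n)\wedge(\forall m\leq H^2_\theta(n))(y\in C_{\tau,m})\}\in u_\tau.
\]
By closing off, find a limit $\delta$ with $\sigma\in\types_\delta$ that is sufficiently large, in the sense of Lemma~\ref{diagonal}, for all of these sequences with $\theta\in\types_\delta$. Write $X=X^\delta$, $x_k=x^\delta_k$ and $m_k=\max(x_{k-1})$. Let $S'\in U$ be almost contained in $S_\tau$ for all $\tau\in\types_\delta$. For each $\theta\in\types_\delta$, all large $k$ satisfy
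\begin{equation}\label{slow}
(\forall\tau\leq\theta)\big([X/k]_\tau\subseteq A^{\tau,\theta}_{m_k}\ \wedge\ S'\setminus S_\tau\subseteq f^{-1}[0,m_k]\big).
\end{equation}
So, for any large $k_0$, there is a nondecreasing cofinal sequence $\langle\theta_k\mid k\geq k_0\rangle$ in $\types_\delta$ such that~\eqref{slow} holds with $\theta=\theta_k$. We index everything by $k\geq k_0$.

By (T1) and (T2) there are $\varepsilon>\delta$ and $j_0$ such that the terms $x^\varepsilon_j$ with $j\geq j_0$ are as in the definition of $X^\varepsilon\leq^*X$, and each uses only terms $x_k$ with $k\geq k_0$ and $\theta_k\geq\tau^\varepsilon_j\res\delta$. If $x_k$ contributes the piece $(\eta,\pi x_k)$ to one of them, put $y_k=\pi x_k$. Otherwise put $y_k=\dom(x_k)\in W_0$. In both cases the type $\tau_k$ of $y_k$ is at most $\theta_k$, and $y_k\in[X/k]_{\tau_k}$. By (M3), $[X^\varepsilon/j_0]_\sigma\subseteq[Y]_\sigma$, so $[Y]_\sigma\in u_\sigma$.

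The intervals $J^i_k=[H^i_{\theta_k}(m_k),H^{i+1}_{\theta_k}(m_k))$, for $i\in\{1,2\}$, lie between $x_{k-1}$ and $x_k$ and are pairwise disjoint. Choose $i$ such that $S=S'\setminus f^{-1}[\bigcup_kJ^i_k]\in U$, and let $n_k=\min(J^i_k)$. Clause (1) follows from~\eqref{slow} and from $n_{k+1}\geq H_{\theta_{k+1}}(\max(x_k))$. If $a\in S$ and $f(a)\geq n_k$, then $a\in S_{\tau_k}$ and $f(a)\geq H_{\theta_k}(n_k)$, so $a\in S_{\tau_k,n_k}$. This proves (2). In the absence of $U$, either value of $i$ will do.
\end{proof}

\section{Destroying a P-point}

The following forcing notion is a variant of those that Shelah used to control selective ultrafilters and P-points~\cite[VI.5 and XVIII.4]{shelah}. Lemma~\ref{kill} adapts his proof that there may be no P-points (see~\cite{wimmers}). All trees and subtrees will be nonempty and without maximal nodes. We write $T_t$ for the set of nodes of $T$ comparable with $t$, and $\suc_T(t)=\{h\mid t^\frown h\in T\}$.

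\begin{definition}
Let $U$ be a P-point, let $f:\omega\longrightarrow\omega$ be finite-to-one, and put $I_l=f^{-1}[\{l\}]$. A set $F\subseteq 2^{I_l\times l}$ is \emph{$k$-free on $A$} if every function $(A\cap I_l)\times k\longrightarrow2$ has an extension in $F$. A node $t$ of a tree $T\subseteq\bigcup_n\prod_{l<n}2^{I_l\times l}$ is $k$-free on $A$ if $\suc_T(t)$ is. The forcing $\mathbb S(U,f)$ consists of those trees such that, for each $k$, there is an $A\in U$ on which all nodes are $k$-free. It is ordered by inclusion.
\end{definition}

If $A\cap I_l=\varnothing$, then every node of length $l$ is $k$-free on $A$. Hence $T_t$ is a condition whenever $T$ is. Finite unions of conditions are also conditions.

\begin{lemma}\label{proper}
Given $T\in\mathbb S(U,f)$ and dense open sets $D_n$, there is a $T'\leq T$ such that, for each $n$, $T'_t\in D_n$ for all sufficiently long $t\in T'$. Moreover, $\mathbb S(U,f)$ is proper and $\omega^\omega$-bounding.
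\end{lemma}

\begin{proof}
In the P-point game, I plays $A_n\in U$, II plays a finite $a_n\subseteq A_n$, and II wins if $\bigcup_na_n\in U$. Player I has no winning strategy~\cite[Theorem 4.4.4]{bj}. Let I start with $T^0=T$ and $m_0=0$. In inning $n$, he shrinks $T^n_t$ to a member of $D_n$ for each node $t$ of length $m_n$, and lets $T^{n+1}$ be the union of the results. He plays an $A_n\in U$, disjoint from $f^{-1}[0,m_n)$, on which all nodes of $T^{n+1}$ are $n$-free. After II's move he picks $m_{n+1}>m_n$ above $f[a_n]$. Take a play won by II, and let $T'=\bigcap_nT^n$. This tree agrees with $T^{n+1}$ up to length $m_{n+1}$, so its nodes are $k$-free on $\bigcup_{n\geq k}a_n$. Thus $T'$ is as required, and $\omega^\omega$-bounding follows. If $T$ belongs to a countable elementary submodel $N$, the $D_n$ list the dense open sets in $N$, and I makes his choices in $N$, then $T'$ is $N$-generic.
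\end{proof}

\begin{lemma}\label{kill}
Let $r$ be the generic branch added to $\V$ by $\mathbb S(U,f)$. Let $\V'\supseteq\V[r]$ be an extension in which every element of $\omega^\omega$ is dominated by one from $\V$. Then no P-point of $\V'$ extends $U$.
\end{lemma}

\begin{proof}
Suppose that $U'$ is such a P-point. Put $g_j(i)=r(f(i))(i,j)$, which is defined when $f(i)>j$. Fix $\epsilon<2$ such that $\{i\mid g_j(i)=\epsilon\}\in U'$ for infinitely many $j$. There is an increasing sequence $\langle k_n\rangle\in\V$ such that each $[k_n,k_{n+1})$ contains such a $j$. Thus
\[
B_n=\{i\mid(\exists j\in[k_n,k_{n+1}))(g_j(i)=\epsilon)\}\in U'.
\]
Choose $B\in U'$ and $H\in\omega^\omega\cap\V$ with $B\setminus H(n)\subseteq B_n$ for all $n$.

Work in $\V$, and let $T$ be any condition. Choose $A_n\in U$, with $\min(A_n)\geq H(n)$, on which all nodes of $T$ are $k_{n+1}$-free. Let $A\in U$ be a subset of $A_0$ almost contained in every $A_n$. Let $n(l)$ be the largest $n\leq l$ with $A\cap I_l\subseteq A_n$, and note that $n(l)\to\infty$. At each node of length $l$, keep only the successors that are constantly $1-\epsilon$ on $(A\cap I_l)\times[k_{n(l)},k_{n(l)+1})$. The node remains $k_{n(l)}$-free on $A$, so we obtain a condition. By genericity, $r$ is a branch through a condition obtained in this way. For the corresponding $A$, each $i\in A$ satisfies $i\geq H(n)$ and $i\notin B_n$, where $n=n(f(i))$. Therefore $A\cap B=\varnothing$, a contradiction.
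\end{proof}

\section{Preserving a tower}

A proper $\omega^\omega$-bounding forcing preserves (T1) and (T2), so only (T3) is at stake. In a generic extension we let $\Phi_\tau=\bigcap_\delta K_\tau(X^\delta)$ be the semigroup of ultrafilters extending $u_\tau$. These semigroups satisfy the hypotheses of Lemma~\ref{coherent}. We will repeatedly use the following consequence of $u_\tau$ being an ultrafilter in the ground model: if a condition forces that $\mathring B$ meets every member of $u_\tau$, then for $u_\tau$-most $y$ it has an extension forcing $y\in\mathring B$.

\begin{definition}
A pair $(U,f)$, with $U$ a P-point and $f$ finite-to-one, is \emph{admissible} in either of the following cases.
\begin{enumerate}
\item[(I)] $f$ is the identity, and $U$ is nearly coherent with neither $\min(u)$ nor $\max(u)$.
\item[(II)] We are in the ordered setting, $f(U)=\varphi(u)$ for some $\varphi\in\{\min,\max\}$, and $f$ is one-to-one on no member of $U$.
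\end{enumerate}
For a word $y$, let $\Lambda(y)=\omega$ in case (I), and $\Lambda(y)=\{\varphi(y)\}$ in case (II).
\end{definition}

Fix an admissible pair and a condition $T\in\mathbb S(U,f)$. We will use $T$ itself, ordered by end-extension, as an auxiliary countable forcing notion. Whenever a \emph{node} is said to force something, this is the forcing meant.

\begin{lemma}\label{step}
There are $T$-names $\mathring e_\tau$ for a coherent system, with $\mathring e_\tau\in\Phi_\tau$, that have the following property. If $t\Vdash\mathring B\in\mathring e_\tau$ and $k<\omega$, then there are $C\in u_\tau$ and $S\in U$ such that, for each $y\in C$, there is a subtree $T^y\subseteq T_t$ in which all sufficiently long nodes force $y\in\mathring B$ and all nodes with length in $\Lambda(y)$ are $k$-free on $S$.
\end{lemma}

The difficulty in case (I) is that $U$ may concentrate between $\min(y)$ and $\max(y)$. We can then prune $T$ only near the two ends of $y$, and whatever happens in between has to be repaired at the end. The smallest ideal of $\Phi_\tau$ makes this possible.

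\begin{proof}[Proof of Lemma~\ref{step} in case (I)]
We first work in the extension by $T$. Each $\pi\in\mor(\tau,\sigma)$ maps $\Phi_\tau$ onto $\Phi_\sigma$, since $\pi[C]\in u_\sigma$ for all $C\in u_\tau$. So it maps the smallest two-sided ideal of $\Phi_\tau$ into that of $\Phi_\sigma$. The closure $K_\tau$ of the smallest ideal of $\Phi_\tau$ is a right ideal, hence a semigroup. Lemma~\ref{coherent} gives a coherent system with $e_\tau\in K_\tau$.

Call a subset of $W_\tau$ \emph{null} if it is disjoint from a member of $u_\tau$, and \emph{positive} otherwise. Given $B\in e_\tau$, put
\[
Z=\{z\mid -z+B\text{ is null}\},\qquad R=\{x\mid -x+Z\text{ is positive}\}.
\]
For ground-model $E\in u_\tau$, we compute $E^\star$ in the ground model using the idempotent $u_\tau$. If $-z+B$ is disjoint from $E$, then $z\cup w\in Z$ for every $w\in E^\star$ above $z$. Thus $-z+Z\in u_\tau$ for all $z\in Z$, and in particular $Z\subseteq R$.

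We claim that $W_\tau\setminus R$ is positive. Suppose instead that $D\subseteq R$ for a ground-model $D\in u_\tau$. We show by induction that finite intersections of the sets $-x+Z$, for $x\in D^\star$, are positive. Let $P=\bigcap_{i<m}(-x_i+Z)$ be positive, let $x_m\in D^\star$, and let $E\in u_\tau$ be in the ground model. Choose $w\in P\cap(-x_m+D)\cap E^\star$. The sets $-w+E$ and $-(x_i\cup w)+Z$, for $i<m$, belong to $u_\tau$, while $-(x_m\cup w)+Z$ is positive. If $w'$ is in all of them, then $w\cup w'\in E\cap P\cap(-x_m+Z)$, completing the induction.

Hence some $q\in\Phi_\tau$ contains $-x+Z$ for all $x\in D^\star$. Since $e_\tau\in K_\tau$, some $p$ in the smallest ideal contains $B$. Then $Z\in p+q$. As $p$ lies in a minimal right ideal, $p=p+q+q'$ for some $q'\in\Phi_\tau$. It follows that $-z+B\in q'$ for some $z\in Z$. This is impossible, so the claim holds.

Return to the ground model, and let $t\Vdash\mathring B\in\mathring e_\tau$. By the claim and the definition of $Z$, we can make the following choices.
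\begin{enumerate}
\item[(a)] For each $s\supseteq t$, a set $C(s)\in u_\tau$; and for each $x\in C(s)$, a set $E(s,x)\in u_\tau$ and a node $t_1(s,x)\supseteq s$ forcing $x\cup w\notin\mathring Z$ for all $w\in E(s,x)\cup\{\varnothing\}$.
\item[(b)] For each $s'\supseteq t$ and $z$ with $s'\Vdash z\notin\mathring Z$, a set $E'(s',z)\in u_\tau$; and for each $v\in E'(s',z)$, a node $t_2(s',z,v)\supseteq s'$ forcing $z\cup v\in\mathring B$.
\end{enumerate}
Let $H$ be strictly increasing, with $H(n)>n+|t|$, and such that $H(n)$ bounds the lengths of $t_1$ and $t_2$ whenever their arguments have length or maximum at most $n$. Let $A_n\in u_\tau$ consist of the words with minimum at least $H(n)$ that belong to all sets $C(s)$, $E(s,x)$, $E'(s',z)$ whose arguments have length or maximum at most $H(n)$. By Lemma~\ref{diagonal}, fix $X=X^\delta$ with $\tau\in\types_\delta$, and $j_0>0$, such that $[X/j]_\tau\subseteq A_{\max(x_{j-1})}$ for $j\geq j_0$. Put $l_j=H(\max(x_{j-1}))$. For $j\geq j_0$, the $\tau$-pieces of $x_j$ have domains within $[l_j,l_{j+1})$.

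Collapse each of these intervals to a point. By (I), the image of $U$ differs from the images of $\min(u)$ and $\max(u)$. So some union $S\in U$ of these intervals belongs to neither $\min(u)$ nor $\max(u)$. Let $C$ consist of those $y\in[X/j_0]_\tau$ that use at least two terms and satisfy $\min(y),\max(y)\notin S$. Since $u_\tau$ is idempotent, $C\in u_\tau$.

Write $y\in C$ as $x\cup w\cup v$, where $x$ is its first piece, taken from $x_i$, and $v$ is its last piece, taken from $x_j$. We obtain $T^y$ by pruning $T_t$ twice. Above each node $s$ of length $l_i$, keep a single path through $t_1(s,x)$ up to length $l_{i+1}$. As $w\in E(s,x)\cup\{\varnothing\}$, every surviving node $s'$ of length $l_j$ forces $x\cup w\notin\mathring Z$. Above each such $s'$, keep a single path through $t_2(s',x\cup w,v)$ up to length $l_{j+1}$. The choice of $H$ and $X$ ensures that these nodes are defined and short enough. All nodes of $T^y$ of length $l_{j+1}$ force $y\in\mathring B$. Only nodes with lengths in $[l_i,l_{i+1})\cup[l_j,l_{j+1})$ have lost successors, and these intervals miss $S$. It remains to intersect $S$ with a member of $U$ on which all nodes of $T_t$ are $k$-free.
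\end{proof}

For case (II) we need a partition property of free sets. Say that $F\subseteq2^{I\times k}$ \emph{fills} $J\subseteq I$ if $F$ projects onto $2^{J\times k}$.

\begin{lemma}\label{cover}
For all $k,c\geq1$ there is a $d$ with the following property. If $I$ is finite and $F$ contains at least a fraction $1/c$ of $2^{I\times k}$, then all but at most $d$ points of $I$ are covered by $2^{k+1}$ sets that $F$ fills.
\end{lemma}

\begin{proof}
By Pajor's lemma~\cite{pajor}, $F$ projects onto $2^E$ for at least $|F|$ sets $E\subseteq I\times k$. Let $\mu$ be the product measure on $\wp(I)$ in which each point has probability $2^{-k}$. For uniformly random $E$, the set $\{i\mid\{i\}\times k\subseteq E\}$ has distribution $\mu$. So the family $\mathscr D$ of sets filled by $F$ has $\mu(\mathscr D)\geq1/c$.

Talagrand's inequality~\cite[Theorem 3.1.1]{talagrand} states that, outside a set of measure at most $2^{-m}\mu(\mathscr D)^{-2}$, for each point of the product space there are two members of $\mathscr D$ such that the point differs from both on fewer than $m$ coordinates. Fix $m$ with $2^{k-m}c^2<1$, and partition $I$ at random into $2^k$ classes. Each class has distribution $\mu$, so with positive probability each class is covered by two members of $\mathscr D$ and fewer than $m$ further points. Take $d=2^km$.
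\end{proof}

\begin{lemma}\label{big}
In case (II), let $A\in U$ and $k\geq1$. For each $y\in\fin$, let $\chi_y$ be a $2$-colouring of $2^{(A\cap I_{\varphi(y)})\times k}$. Then there are $A'\in U$, with $A'\subseteq A$, and $i<2$ such that $\chi_y^{-1}(i)$ fills $A'\cap I_{\varphi(y)}$ for $u$-most $y$.
\end{lemma}

\begin{proof}
In Theorem~\ref{blassthm}(2), the last two forms give images that are not P-points, since $\min$ induces a function that is neither constant nor finite-to-one on any of their members. As $U$ is a non-selective P-point, it is not an image of $u$. Consequently, given sets $E(y)\subseteq\omega$ of bounded size, some member of $U$ is disjoint from $E(y)$ for $u$-most $y$.

It suffices to find $C\in u$, $S\in U$ and, for each $l\in\varphi[C]$, a cover of $S\cap A\cap I_l$ by sets $J^j_l$, $j<2^{k+1}$, such that each $\chi_y$ with $y\in C$ and $\varphi(y)=l$ has a colour class filling all of them. Indeed, $S\cap A\cap f^{-1}[\varphi[C]]\in U$, so one of the sets $\bigcup_lJ^j_l$ belongs to $U$, and $u$ selects the colour.

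Suppose that $\varphi=\min$. The function $y\longmapsto(\min(y),\chi_y)$ takes finitely many values for each value of $\min(y)$. By Theorem~\ref{blassthm}(2), on a member of $u$ it depends only on $\min(y)$. For each $l=\min(y)$ apply Lemma~\ref{cover} to the larger colour class, and use the first paragraph to avoid the uncovered points.

Suppose that $\varphi=\max$. For $n\leq\min(y)$, apply Lemma~\ref{cover} to a largest class of the common refinement of the colourings $\chi_{x\cup y}$, for $x\subseteq n$. The size of the uncovered set $E_n(y)$ has a bound independent of $y$. So there are $C_{0,n}\in u$ and $S_{0,n}\in U$ with $E_n(y)\cap S_{0,n}=\varnothing$ for all $y\in C_{0,n}$. Take $Y$, $S$ and $\langle n_m\rangle$ from Lemma~\ref{selection}, with $b(0,n)=n+1$. Then $S\cap E_{n_m}(y_m)=\varnothing$ for all $m$. Every member of $\fu(Y)$ has the form $x\cup y_m$ with $x\subseteq n_m$, so $C=\fu(Y)$ works.
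\end{proof}

\begin{proof}[Proof of Lemma~\ref{step} in case (II)]
For a $T$-name $\mathring B$ for a subset of $\fin$, let $F(s,y,\mathring B)$ be the set of $h\in\suc_T(s)$ such that some extension of $s^\frown h$ forces $y\in\mathring B$. Say that $t$ \emph{reaches} $\mathring B$ if, for each $k$, there is an $A\in U$ such that $u$-most $y$ satisfy
\begin{equation}\label{reach}
F(s,y,\mathring B)\text{ is $k$-free on $A$ for some $s\supseteq t$ of length }\varphi(y).
\end{equation}
Every node reaches $\fin$, and no node reaches the complement of a member of $u$. If $t$ reaches $\mathring B$, then so do its initial segments, and $t$ reaches every set that it forces to include $\mathring B$. If $t$ reaches $\mathring B_0\cup\mathring B_1$, then it reaches one of the two. To see this, given $k$, $A$, $y$ and $s$ as in~\eqref{reach}, colour each function $(A\cap I_{\varphi(y)})\times k\longrightarrow2$ by an $i$ such that it has an extension in $F(s,y,\mathring B_i)$. Then apply Lemma~\ref{big}, and take a colour that occurs for infinitely many $k$.

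Therefore, if $r$ is a $T$-generic branch, the sets $\mathring B[r]$ such that some initial segment of $r$ does not reach $\mathring B$ form a proper ideal. The ultrafilters disjoint from this ideal form a nonempty closed set $\Psi\subseteq\Phi_0$. Any node forcing $\mathring B$ to belong to a member of $\Psi$ reaches $\mathring B$.

We show that $\Psi$ is a semigroup. Let $t$ force that $\mathring p,\mathring q\in\Psi$ and $\mathring B\in\mathring p+\mathring q$; it suffices to prove that $t$ reaches $\mathring B$. Let $\mathring D$ name $\{x\mid -x+\mathring B\in\mathring q\}$, so $t\Vdash\mathring D\in\mathring p$. Fix $k$. Since $u=u+u$, we need only find an $A\in U$ such that, for $u$-most $x$ and then for $u$-most $v$, the set $y=x\cup v$ satisfies~\eqref{reach}.

If $\varphi=\min$, let $A$ witness for $k$ that $t$ reaches $\mathring D$. For $u$-most $x$ there is an $s\supseteq t$ of length $\min(x)$ with $F(s,x,\mathring D)$ being $k$-free on $A$. For each of the finitely many $h$ in this set, some extension of $s^\frown h$ forces $-x+\mathring B\in\mathring q$. Hence $F(s,x\cup v,\mathring B)\supseteq F(s,x,\mathring D)$ for $u$-most $v$.

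If $\varphi=\max$, then for $u$-most $x$ some extension of $t$ forces $x\in\mathring D$, and so reaches $-x+\mathring B$. Let $A_x\in U$ witness this for $k$, and let $A\in U$ be almost contained in all the $A_x$. For each such $x$, $u$-most $v$ satisfy $A\cap I_{\max(v)}\subseteq A_x$, and~\eqref{reach} follows.

Now let $\mathring e_0$ name an idempotent of $\Psi$. If $t\Vdash\mathring B\in\mathring e_0$, then $t$ reaches $\mathring B$. Given $k$, let $S$ be the corresponding set $A$, and let $C$ be the set of $y$ satisfying~\eqref{reach}. For $y\in C$ with witness $s$, and each $h\in F(s,y,\mathring B)$, choose $t_h\supseteq s^\frown h$ forcing $y\in\mathring B$. Then $T^y=\bigcup_hT_{t_h}$ is as required.
\end{proof}

\begin{theorem}\label{single}
If $(U,f)$ is admissible, then the tower remains a tower after forcing with $\mathbb S(U,f)$.
\end{theorem}

\begin{proof}
Let $T$ be a condition and let $\mathring D$ be an $\mathbb S(U,f)$-name for a subset of $W_\sigma$. By Lemma~\ref{proper}, we may assume that for each $z$, $T_t$ decides $z\in\mathring D$ whenever $t$ is sufficiently long. Let $\mathring A$ be the $T$-name for the set of those $z$ such that $T_t\Vdash z\in\mathring D$ for some $t$ on the generic branch. Take $\mathring e_\tau$ from Lemma~\ref{step}. Replacing $\mathring D$ by its complement if necessary, fix a node $t_0\Vdash\mathring A\in\mathring e_\sigma$.

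For each $n$ there are finitely many pairs $(t,s)$ such that $t\supseteq t_0$ has length $n$, $s\subseteq W_\sigma$ consists of words with maximum below $n$, and $t\Vdash s\subseteq\mathring A^\star$. By~\eqref{gg}, for each such pair and each $\tau$ we may apply Lemma~\ref{step}, with $k=n$, to $t$ and $\{y\in W_\tau\mid s\oplus y\subseteq\mathring A^\star\}$. Let $C_{\tau,n}$ and $S_{\tau,n}$ be the intersections of the resulting sets. Choose $b(\tau,m)>m$ to be a sufficient length, in the sense of that lemma, for the finitely many trees $T^y$ that arise with $n\leq m$ and $\max(y)\leq m$.

Apply Lemma~\ref{selection} with $n_0\geq|t_0|$, and put $s_0=\varnothing$ and $s_{k+1}=s_k\oplus y_k$. We build $T'\subseteq T$ so that its nodes of length $n_k$ force $s_k\subseteq\mathring A^\star$. Start with one extension of $t_0$ of length $n_0$. Above each node $t$ of length $n_k$, continue up to length $n_{k+1}$ with the tree $T^{y_k}$ associated to $(t,s_k)$. The choice of $b$ maintains the inductive hypothesis.

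Let $S'=S\cap f^{-1}[\bigcup_k\Lambda(y_k)]$. In case (I) this is $S$. In case (II) it belongs to $U$ because $\varphi[\fu(Y)]\in\varphi(u)=f(U)$. Every node of $T'$ with length in $[n_k,n_{k+1})$ is $n_k$-free on $S'$, so $T'$ is a condition. For each $z\in[Y]_\sigma=\bigcup_ks_k$, all sufficiently long $t\in T'$ force $z\in\mathring A$, and thus satisfy $T_t\Vdash z\in\mathring D$. Therefore $T'\Vdash[Y]_\sigma\subseteq\mathring D$. Since $[Y]_\sigma\in u_\sigma$, we are done.
\end{proof}

\section{Countable support iterations}

We now deal with limit stages. Theorem~\ref{limit} is the analogue for towers of the preservation theorems of Blass and Shelah~\cite{blassshelah} for P-points and of Eisworth~\cite{eisworth} for stable ordered union ultrafilters. Its proof follows the outline of the former.

\begin{lemma}\label{finite}
Let $\mathbb P$ be a forcing notion preserving $\omega_1$, let $\mathring e_\tau$ name a coherent system with $\mathring e_\tau\in\Phi_\tau$, and let $p\Vdash\mathring A\in\mathring e_\sigma$. Then there is a $C\in u_\sigma$ such that, for every finite $s\subseteq C$, some extension of $p$ forces $s\subseteq\mathring A^\star$.
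\end{lemma}

\begin{proof}
Let $\mathscr S$ be the family of finite $s\subseteq W_\sigma$ that some extension of $p$ forces into $\mathring A^\star$. By~\eqref{gg}, $\{y\in W_\tau\mid s\oplus y\in\mathscr S\}\in u_\tau$ for all $s\in\mathscr S$. Let $C_{\tau,n}$ be the intersection of these sets over the $s\in\mathscr S$ whose members lie below $n$. Take $Y$ from Lemma~\ref{selection}, with $b(\tau,n)=n+1$, and let $C=[Y]_\sigma$.
\end{proof}

\begin{theorem}\label{limit}
Let $\mathbb P_\lambda$ be a countable support iteration, of limit length, of proper $\omega^\omega$-bounding forcing notions. If every $\mathbb P_\alpha$ with $\alpha<\lambda$ preserves the tower, then so does $\mathbb P_\lambda$.
\end{theorem}

\begin{proof}
The forcing $\mathbb P_\lambda$ is proper and $\omega^\omega$-bounding, and no reals first appear at stages of uncountable cofinality (see~\cite{abraham}). So we need only verify (T3) when there is a cofinal sequence $0=\alpha_0<\alpha_1<\cdots$ in $\lambda$. Let $\mathring e_\tau$ be $\mathbb P_\lambda$-names for a coherent system with $\mathring e_\tau\in\Phi_\tau$. Given $p\Vdash\mathring A\in\mathring e_\sigma$, it suffices to find $B\in u_\sigma$ and a condition forcing both that $p$ is in the generic filter and that $B\subseteq\mathring A$.

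In $\V[G_\alpha]$, call a pair $(p',C)$ \emph{$\alpha$-good} if $p'\leq p$, $p'\res\alpha\in G_\alpha$, $C\in u_\sigma\cap\V$, and for every finite $s\subseteq C$ there is a $p''\leq p'$ with $p''\res\alpha\in G_\alpha$ that forces $s\subseteq\mathring A^\star$. By Lemma~\ref{finite}, some pair $(p,C^0)$ is $0$-good. Take a countable elementary submodel $N$ containing all of the above, and let $\delta=N\cap\omega_1$. By (T1) we may fix $B=[X^\delta/k]_\sigma\subseteq C^0$.

\smallskip
\noindent\emph{Claim.} Let $\alpha<\alpha'$ be in $N\cap\lambda$, and let $G_\alpha$ contain an $N$-generic condition. Let $(p',C)\in N$ be $\alpha$-good with $B\subseteq C$, let $D\in N$ be dense open in $\mathbb P_\lambda$, and let $s\subseteq B$ be finite. Then there is a pair $(p'',C')\in N$ such that $p''\leq p'$, $p''\in D$, $p''\res\alpha\in G_\alpha$, $p''\Vdash s\subseteq\mathring A$, $B\subseteq C'$, and $p''\res\alpha'$ forces that $(p'',C')$ is $\alpha'$-good.
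\smallskip

To prove the claim, work first in $N[G_\alpha]$. For each $n$ let $s_n=\{z\in C\mid\max(z)\leq n\}$. Choose $p_n\leq p'$ in $D$, with $p_n\res\alpha\in G_\alpha$, forcing $s_n\subseteq\mathring A^\star$. Then $p_n$ forces
\[
\mathring A_n=\mathring A^\star\cap\bigcap_{z\in s_n}(-z+\mathring A^\star)\in\mathring e_\sigma.
\]
Lemma~\ref{finite} applies in the extension by $\mathbb P_{\alpha'}$ to the quotient forcing, $p_n$ and $\mathring A_n$. Strengthening $p_n$ below $\alpha'$, while keeping $p_n\res\alpha\in G_\alpha$, we may assume that $p_n\res\alpha'$ forces a particular $E_n\in u_\sigma\cap\V$ to satisfy the conclusion of that lemma. Thus $p_n\res\alpha'$ forces that $(p_n,C_n)$ is $\alpha'$-good, where
\[
C_n=s_n\cup E_n\cup\{z\cup y\mid z\in s_n\wedge y\in E_n\}.
\]
The sequence $\langle E_n\mid n<\omega\rangle$ belongs to $N[G_\alpha]$, and $N[G_\alpha]\cap\omega_1=\delta$. By Lemma~\ref{diagonal} and elementarity, for all large $j$ we have $[X^\delta/(j+1)]_\sigma\subseteq E_n$, where $n=\max(x^\delta_j)$. Since $\sigma\in\types_\delta$, cutting a member of $B$ after $n$ gives a lower part in $s_n\cup\{\varnothing\}$ and a remainder in $E_n\cup\{\varnothing\}$. Hence $B\subseteq C_n$. For $j$ so large that $s\subseteq s_n$, the pair $(p_n,C_n)\in N[G_\alpha]\cap\V=N$ proves the claim.

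Recall the properness iteration lemma~\cite[Lemma 31.17]{jech}: if an $N$-generic $q\in\mathbb P_\alpha$ forces that $\mathring r\in\mathbb P_{\alpha'}\cap N$ and $\mathring r\res\alpha\in G_\alpha$, then some $N$-generic $q'\in\mathbb P_{\alpha'}$ with $q'\res\alpha=q$ forces $\mathring r\in G_{\alpha'}$. Starting from $(p,C^0)$, alternate this lemma with the claim. We obtain $N$-generic conditions $q_m\in\mathbb P_{\alpha_m}$ with $q_{m+1}\res\alpha_m=q_m$, and names $(\mathring p^m,\mathring C^m)$ that $q_m$ forces to be $\alpha_m$-good pairs in $N$ with $B\subseteq\mathring C^m$. We arrange that $\mathring p^{m+1}$ extends $\mathring p^m$, belongs to the $m$-th dense open set in $N$, and forces the first $m$ elements of $B$ into $\mathring A$. As usual, $\bigcup_mq_m$ forces every $\mathring p^m$ into the generic filter, and so it forces $B\subseteq\mathring A$.
\end{proof}

Let $\diamondsuit(S^2_1)$ denote the diamond principle on $\{\alpha<\omega_2\mid\cf(\alpha)=\omega_1\}$. Together with $\ch$, it holds in the constructible universe.

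\begin{lemma}\label{model}
Suppose that $\V\vDash\ch+\diamondsuit(S^2_1)$, and fix a tower in either setting. There is a proper, $\omega^\omega$-bounding, cardinal-preserving extension in which the tower remains a tower, $\mathfrak c\leq\omega_2$, and there are no admissible pairs.
\end{lemma}

\begin{proof}
Iterate for $\omega_2$ steps with countable support. If the diamond sequence at $\alpha$ codes a $\mathbb P_\alpha$-name for a P-point $U$ that occurs in an admissible pair $(U,f)$, force with $\mathbb S(U,f)$ for one such $f$. Otherwise use the trivial forcing. The iterands are proper and of size at most continuum. Hence $\ch$ holds at every intermediate stage, the iteration is $\omega_2$-c.c., and $\mathfrak c\leq\omega_2$ at the end~\cite{abraham}. By Theorems~\ref{single} and~\ref{limit}, the tower is preserved throughout.

Suppose that $(U',f)$ is admissible in $\V[G]$. By the usual reflection argument, for all $\alpha$ of cofinality $\omega_1$ in some club, the set $U=U'\cap\V[G_\alpha]$ is a P-point of $\V[G_\alpha]$, named by the restriction of a fixed name for $U'$. Choose such an $\alpha$ at which this name is guessed and $f\in\V[G_\alpha]$. Then $(U,f)$ is admissible in $\V[G_\alpha]$. This is clear in case (II). In case (I), an equality $g(U)=g(\varphi(u))$ with $g$ finite-to-one would give $g(U')=g(\varphi(u))$ in $\V[G]$, since $u$ still generates an ultrafilter. Thus we forced with some $\mathbb S(U,f')$ at stage $\alpha$, and $U'$ contradicts Lemma~\ref{kill}.
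\end{proof}

We can now establish our two consistency results.

\begin{theorem}\label{twoppoints}
Suppose that $\V\vDash\ch+\diamondsuit(S^2_1)$, and let $u$ be any ordered union ultrafilter. There is a generic extension satisfying $\covm=\mathfrak d=\omega_1<\omega_2=\mathfrak c$ in which $u$ generates a stable ordered union ultrafilter and every P-point is isomorphic to $\min(u)$ or to $\max(u)$. In particular, there are exactly two P-points up to isomorphism.
\end{theorem}

\begin{proof}
By Lemma~\ref{exist}, $u$ is generated by a tower in the ordered setting. In the extension given by Lemma~\ref{model}, $u$ generates an ordered union ultrafilter, which is stable by Theorem~\ref{stable}. Let $U$ be a P-point there. Since (I) fails, $g(U)=g(\varphi(u))$ for some finite-to-one $g$ and some $\varphi\in\{\min,\max\}$. As $\varphi(u)$ is selective, $g$ is one-to-one on one of its members. Composing with an inverse, we get a finite-to-one $f$ with $f(U)=\varphi(u)$. Since (II) fails, $f$ is one-to-one on a member of $U$, so $U$ is isomorphic to $\varphi(u)$.

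The extension is $\omega^\omega$-bounding, so $\covm\leq\mathfrak d=\omega_1$. Finally, $\mathfrak c=\omega_2$, because $\ch$ yields infinitely many non-isomorphic selective ultrafilters.
\end{proof}

\begin{theorem}\label{noselective}
Suppose that $\V\vDash\ch+\diamondsuit(S^2_1)$. There is a generic extension satisfying $\covm=\mathfrak d=\omega_1<\omega_2=\mathfrak c$ in which there is a (stable) union ultrafilter $u$, but there are no selective ultrafilters and no ordered union ultrafilters. Moreover, every P-point is nearly coherent with $\min(u)$ or with $\max(u)$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{model} to a tower in the full setting, which exists by Lemma~\ref{exist}. In the extension, $u=u_0$ is a union ultrafilter. Since (I) always fails, every P-point is nearly coherent with $\min(u)$ or with $\max(u)$. Lemma~\ref{noimages}, applied in the extension, shows that no P-point is selective. Hence there are no ordered union ultrafilters either. The cardinal characteristics are computed as before.
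\end{proof}

We conclude with two questions that our methods leave open. In both models $u$ has a base of size $\omega_1$, and both contain Q-points because $\mathfrak d=\omega_1$. Removing the Q-points would therefore require an iteration that is not $\omega^\omega$-bounding.

\begin{question}
Does the existence of a union ultrafilter imply the existence of a Q-point?
\end{question}

In the model of Theorem~\ref{twoppoints}, all union ultrafilters have the same two P-points as images, but we do not know whether they are all isomorphic.

\begin{question}
Is it consistent that there is exactly one union ultrafilter up to isomorphism?
\end{question}

\end{document}
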